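\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thrm}{Theorem}[subsection]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemm}[thrm]{Lemma}
\newtheorem{corr}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{nttn}[thrm]{Notation}
\newtheorem{xmpl}[thrm]{Example}
\newtheorem{rmrk}[thrm]{Remark}

\newcommand\deffont[1]{\textbf{#1}}
\newcommand\Rel{\mathit{Rel}}
\newcommand\Id{\mathrm{Id}}
\newcommand\cmp{\mathbin{;}}
\newcommand\conv{^{\smile}}
\newcommand\cyl{\mathsf{c}}
\newcommand\act{{\cdot}}
\newcommand\TM{\mathcal{T}}
\newcommand\Full{\mathfrak{F}}
\newcommand\tp{\mathit{tp}}
\newcommand\view{\mathit{view}}
\newcommand\Keeps{\mathsf{Keeps}}
\newcommand\Child{\mathsf{Child}}
\newcommand\Parent{\mathsf{Parent}}
\newcommand\Owns{\mathsf{Owns}}
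\newcommand\For{\mathsf{For}}
\newcommand\Halt{\mathsf{Halt}}
\newcommand\Bottom{\mathsf{Bottom}}
\newcommand\Left{\mathsf{Left}}

\title{Axioms out of reach: a negative solution to the finitization problem for relations of finite arity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An operation on relations is \emph{logical}, in Tarski's sense, when it commutes with every permutation of the underlying set. The finitization problem asks whether algebras of relations can be made finitely axiomatisable by adding finitely many logical operations.

We prove that this is impossible for relation algebras, and for cylindric and polyadic algebras of every finite dimension $n\geq 3$, with or without equality. The new operations need not be definable, additive, monotone, or computable. Whichever ones are chosen, the finite members of the resulting variety are not recursively enumerable, and the associated logic has no finite sound and complete system of axiom and rule schemes.

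The proof divides a computation among several agents, so that all of them together can carry it out, while fewer see only finitely many configurations up to symmetry.
\end{abstract}

\tableofcontents

\section{Introduction}

We show that no choice of additional logical operations gives a finite equational axiomatisation of the calculus of binary relations, or of first-order logic with a fixed number $n\geq 3$ of variables.

Our starting point is the work of Gabbay \cite{gabbay}, who axiomatises first-order logic by finitely many \emph{nominal} equations. His algebras have an infinite supply of variable names, and his axioms may require a name to be fresh. He compares them with cylindric and polyadic algebras, and argues that ordinary algebra lacks the means to do the same job. To prove a limitation of this kind one must allow ordinary algebra to choose its operations freely, and this leads to an old problem of algebraic logic.

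A reader who knows that problem can go directly to Theorem~\ref{thrm.main} and its corollaries. The main construction is in Figure~\ref{fig.phi}, and the reason it works is Proposition~\ref{prop.glue}.

\subsection{What is the finitization problem?}

Finitely many equations axiomatise the Boolean algebra of sets. Monk proved that the corresponding statement fails for binary relations with composition and converse \cite{monk64}, and for $n$-ary relations with quantifiers and equality when $n\geq 3$ \cite{monk69}.

This might be the fault of the operations. An additional operation can turn infinitely many laws into consequences of a few. Monk conjectured that no choice of operations would help \cite[p.~20]{monk70}, and the question appears as Problem~1 of \cite{henkinmonk}. Some restriction is needed, since naming an arbitrary pairing function on the underlying set does yield a finite axiomatisation \cite{maddux89}. The restriction used by Tarski and Givant \cite[\S3.5]{tarskigivant} is that operations be \emph{logical}, that is, invariant under permutations. For relations of finite arity the problem then reads:
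\begin{quote}
\emph{Can finitely many logical operations be added to the algebras of binary relations, or of $n$-ary relations, so that the variety they generate is finitely axiomatisable?}
\end{quote}
See \cite{nemeti,sayedahmed,maddux23} for its history. Bir\'o, answering a question of J\'onsson, showed that operations definable in first-order logic do not suffice \cite{biro}. To our knowledge the general case has remained open. The survey \cite{sayedahmed} records the belief that the answer is negative, or perhaps independent of set theory. We prove that it is negative.

Our results concern finite arity. Algebras of infinitary relations behave differently; see Subsection~\ref{subsect.related}.

\subsection{The three steps of the proof}

We know almost nothing about an arbitrary logical operation. The proof uses only the fact that its output is at least as symmetric as its inputs.

\begin{itemize}
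\item
\emph{From symmetry to finite algebras.}
Suppose a group acts on $U$ with finitely many orbits on $U^n$. The invariant $n$-ary relations form a finite algebra, closed under \emph{every} logical operation. If there were a finite axiomatisation, we could guess the tables of this algebra and check the axioms, without knowing what the operations mean. So an equation solved by invariant relations would have a finite certificate of solvability.
\item
\emph{From computation to symmetry.}
Given a Turing machine, we write a sentence that has no model if the machine halts, and has a model with finitely many orbits on $n$-tuples if it does not. The difficulty is that the model must contain an infinite computation, whose stages ought to lie in different orbits. We arrange that it takes $n+1$ \emph{agents} to pick out a computation, so that no $n$-tuple can do so.
\item
\emph{From sentences to equations.}
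The sentence never mentions two agents at once. Because of this it can be rewritten as an equation between relations without losing the symmetry. A finite axiomatisation would therefore give finite certificates of non-halting.
\end{itemize}

\subsection{Map of the paper}

Section~\ref{sect.background} fixes definitions and proves two elementary lemmas. Section~\ref{sect.shared} writes down the sentence, and Section~\ref{sect.model} builds its symmetric model. Section~\ref{sect.interp} translates the sentence into algebra (Theorem~\ref{thrm.orbits}). Section~\ref{sect.main} deduces the main results. Earlier work and the sources of our methods are discussed in Section~\ref{sect.conclusions}. The proofs assume only basic model theory and the unsolvability of the halting problem.

\section{Background on relations and symmetry}
\label{sect.background}

\subsection{Basic definitions}

\begin{defn}
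\label{defn.basic}
Suppose $n\geq 2$ and $U$ is a nonempty set. Write $\Rel_n(U)$ for the powerset of $U^n$. Its \deffont{basic operations} are the Boolean operations $0,1,-,\cap,\cup$ together with:
\begin{itemize}
\item
if $n=2$, composition $R\cmp S=\{(u,w)\mid\exists v.\,R(u,v)\wedge S(v,w)\}$, converse $R\conv$, and the identity relation $\Id$;
\item
if $n\geq 3$, the cylindrifications $\cyl_0,\dots,\cyl_{n-1}$, where $\cyl_iR$ is the set of tuples that agree with some member of $R$ outside coordinate $i$.
\end{itemize}
Terms and equations in these operations are \deffont{basic}, of \deffont{dimension} $n$. A basic equation is \deffont{valid} when it holds identically in $\Rel_n(U)$ for every nonempty $U$.
\end{defn}

So the valid basic equations are those of representable relation algebras if $n=2$, and those of representable diagonal-free cylindric algebras if $n\geq 3$.

\begin{nttn}
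\label{nttn.box}
Write $\Box R$ for $-(1\cmp (-R)\cmp 1)$ if $n=2$, and for $-\cyl_0\cdots\cyl_{n-1}(-R)$ if $n\geq3$. In $\Rel_n(U)$ we have $\Box 1=1$, and $\Box R=0$ for $R\neq 1$.

A \deffont{solution} of a basic term $t$ over a nonempty set $U$ is a tuple $\bar R$ from $\Rel_n(U)$ with $t(\bar R)=1$. Thus $t$ has no solution precisely when $\Box t=0$ is valid. We treat a finite system of inclusions and equations as a single term: replace each equation by two inclusions and each inclusion $u\subseteq v$ by $(-u)\cup v$, and intersect the results.
\end{nttn}

\subsection{Logical operations}

A permutation $\pi$ of $U$ acts on $\Rel_n(U)$ by $\pi\act R=\{(\pi u_0,\dots,\pi u_{n-1})\mid \bar u\in R\}$.

\begin{defn}
A set $A\subseteq U$ \deffont{supports} an operation $f:\Rel_n(U)^k\to\Rel_n(U)$ when
$$
\pi\act f(R_1,\dots,R_k)=f(\pi\act R_1,\dots,\pi\act R_k)
$$
for all $R_1,\dots,R_k$ and all permutations $\pi$ fixing $A$ pointwise. Call $f$ \deffont{finitely supported} when a finite set supports it, and \deffont{logical} when the empty set does. Constants are the case $k=0$.
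\end{defn}

In the nominal vocabulary of \cite{gabbay}, logical means equivariant. Note that here it is the individuals that are permuted, and not the names of variables.

\begin{xmpl}
The basic operations are logical. So are the diagonals $\{\bar u\mid u_i=u_j\}$ and the substitutions of coordinates, so cylindric and polyadic set algebras are obtained by adding logical operations to the basic ones.

Other examples are transitive closure, the operations defined by generalised quantifiers or by formulae of higher-order logic, and the operation returning $1$ or $0$ according as $(U,R)$ does or does not belong to an arbitrary fixed class closed under isomorphism.
\end{xmpl}

\begin{lemm}
\label{lemm.finite.subalgebra}
Suppose $\Full$ is an algebra on $\Rel_n(U)$ all of whose operations are supported by one finite set $A$. Suppose $G$ is a group of permutations of $U$ with finitely many orbits on $U^{n+|A|}$. Then some finite subalgebra of $\Full$ contains every $G$-invariant relation in $\Rel_n(U)$.
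\end{lemm}
\begin{proof}
List $A$ as $\bar a$, and let $H$ be its pointwise stabiliser in $G$. Tuples $\bar u,\bar v\in U^n$ lie in the same $H$-orbit if and only if $\bar a\bar u$ and $\bar a\bar v$ lie in the same $G$-orbit. So there are finitely many $H$-invariant relations. They include the $G$-invariant ones. They form a subalgebra, because if the relations $\bar R$ are $H$-invariant and $\pi\in H$ then $\pi\act f(\bar R)=f(\pi\act\bar R)=f(\bar R)$.
\end{proof}

\subsection{Existentially closed models}

Suppose $\Gamma$ is a consistent set of $\forall\exists$-sentences in a finite relational signature. A model $M$ of $\Gamma$ is \deffont{existentially closed} when every existential formula with parameters in $M$ that holds in some model of $\Gamma$ extending $M$ already holds in $M$. Every countable model of $\Gamma$ extends to a countable existentially closed one \cite[Section~8.2]{hodges}, and a union of a chain of existentially closed models is existentially closed.

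Write $\tp_M(\bar a)$ for the set of existential formulae true of the finite tuple $\bar a$ in $M$. If $M$ is existentially closed, this set does not change on passing to a larger model of $\Gamma$. The next lemma is standard.

\begin{lemm}
\label{lemm.homogeneous}
$\Gamma$ has a countable existentially closed model $M$ such that whenever $\tp_M(\bar a)=\tp_M(\bar b)$, some automorphism of $M$ maps $\bar a$ to $\bar b$.
\end{lemm}
\begin{proof}
First, if $M$ is existentially closed and $M'\models\Gamma$ and $\tp_M(\bar a)\subseteq\tp_{M'}(\bar b)$, then the two sets are equal. Indeed, by compactness the atomic diagram of $M$, the elementary diagram of $M'$, and $\bar a=\bar b$ are jointly satisfiable. So $\bar a$ satisfies $\tp_{M'}(\bar b)$ in a model of $\Gamma$ extending $M$, and hence in $M$.

Now suppose $M$ is countable and existentially closed, $\tp_M(\bar a)=\tp_M(\bar b)$, and $c\in M$. The set $\{\theta(\bar b,v)\mid\theta\in\tp_M(\bar ac)\}$ is finitely satisfiable in $M$. Realise it by an element $d$ of a countable elementary extension, and extend that to a countable existentially closed $M'$. By the first paragraph $\tp_{M'}(\bar bd)=\tp_{M'}(\bar ac)$.

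Treat the countably many triples $(\bar a,\bar b,c)$ from $M$ in turn, and take the union. Repeat this $\omega$ times, and take the union again. In the resulting model the pairs of tuples with equal existential types form a back-and-forth system, so each extends to an automorphism.
\end{proof}

\section{Computation shared among agents}
\label{sect.shared}

Fix a deterministic Turing machine $\TM$. It starts on square $0$ of a blank two-way infinite tape, and moves one square left or right at every step. Its transition function is total, and we say it \deffont{halts} when it enters a designated state at some time. The set of such machines that do not halt is not recursively enumerable.

\subsection{Machines as rules}

A \deffont{colour} records the contents of a square: a tape symbol, whether the head is there, and if so its state. For $i,j\in\mathbb N$ let $\kappa(i,j)$ be the colour of square $i-j$ at time $i+j$. From $\TM$ we can compute $c_0=\kappa(0,0)$ and functions $\alpha,\beta,\gamma$ on colours such that
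\begin{gather*}
\kappa(i{+}1,0)=\alpha(\kappa(i,0)),\qquad \kappa(0,j{+}1)=\beta(\kappa(0,j)),\\
\kappa(i{+}1,j{+}1)=\gamma\bigl(\kappa(i,j),\kappa(i{+}1,j),\kappa(i,j{+}1)\bigr).
\end{gather*}
For the first two equations, the square concerned is still blank, and the head can only arrive from its inner neighbour. For the third, by parity the head is not on square $i-j$ at time $i+j+1$. So $\kappa(i,j)$ determines the symbol there at time $i+j+2$, and the other two arguments determine whether the head arrives and in which state.

\begin{defn}
Let $L$ have binary relation symbols $\mathsf H,\mathsf V$ and unary symbols $\Bottom$, $\Left$, and $\mathsf P_c$ for each colour $c$. Write $\Halt(z)$ for the disjunction of the $\mathsf P_c(z)$ such that $c$ carries the halting state.

The \deffont{grid} $D$ is the $L$-structure on $\mathbb N^2$ in which $\mathsf H$ relates $(i,j)$ to $(i{+}1,j)$, $\mathsf V$ relates $(i,j)$ to $(i,j{+}1)$, $\Bottom$ means $j=0$, $\Left$ means $i=0$, and $\mathsf P_c$ means $\kappa(i,j)=c$.
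\end{defn}

\begin{defn}
The \deffont{rules} of $\TM$ are the following, where $c,d,e$ range over colours:
\begin{align*}
\top&\ \Rightarrow\ \exists z.\,\Bottom(z)\wedge\Left(z)\wedge\mathsf P_{c_0}(z)\\
\Bottom(y_1)\wedge\mathsf P_c(y_1)&\ \Rightarrow\ \exists z.\,\mathsf H(y_1,z)\wedge\Bottom(z)\wedge\mathsf P_{\alpha(c)}(z)\\
\Left(y_1)\wedge\mathsf P_c(y_1)&\ \Rightarrow\ \exists z.\,\mathsf V(y_1,z)\wedge\Left(z)\wedge\mathsf P_{\beta(c)}(z)\\
\left.\begin{array}{r}
\mathsf H(y_1,y_2)\wedge\mathsf V(y_1,y_3)\wedge{}\\
\mathsf P_c(y_1)\wedge\mathsf P_d(y_2)\wedge\mathsf P_e(y_3)
\end{array}\right\}&\ \Rightarrow\ \exists z.\,\mathsf V(y_2,z)\wedge\mathsf H(y_3,z)\wedge\mathsf P_{\gamma(c,d,e)}(z).
\end{align*}
We write a rule $\rho$ as $\phi_\rho(\bar y)\Rightarrow\exists z.\chi_\rho(\bar y,z)$, where $\bar y$ has length $k_\rho\leq 3$ and is read as universally quantified. Note that every conjunct of $\chi_\rho$ mentions $z$.
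\end{defn}

\begin{lemm}
\label{lemm.grid}
\begin{enumerate}
\item
If $D\models\phi_\rho(\bar d)$ then there is exactly one $d'$ with $D\models\chi_\rho(\bar d,d')$.
\item
$D$ has a homomorphism to every $L$-structure that satisfies the rules.
\item
$\TM$ halts if and only if some element of $D$ satisfies $\Halt$.
\end{enumerate}
\end{lemm}
\begin{proof}
Part~1 is by inspection, using the equations for $\kappa$. For part~2, choose the image of $(i,j)$ by induction on $i+j$. Use the first rule at $(0,0)$ and the next two along the axes. At $(i{+}1,j{+}1)$ apply the last rule to the images of $(i,j)$, $(i{+}1,j)$, and $(i,j{+}1)$. In each case the conclusion of the rule supplies all the unary facts about the new point, and all its edges from earlier points. For part~3, at time $t$ the head is on a square $p$ with $|p|\leq t$ and $p\equiv t\pmod 2$, so $(p,t)=(i-j,i+j)$ for some $i,j\in\mathbb N$.
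\end{proof}

\subsection{The sentence $\Phi$}

Fix $N\geq 1$. We now make each application of a rule depend on $N+1$ agents. Each contributes a \emph{share}, and the witness $z$ is a common \emph{child} of these shares.

\begin{defn}
\label{defn.phi}
Consider a signature with two sorts, \deffont{agents} and \deffont{objects}, and with:
\begin{itemize}
\item unary symbols $\mathsf X_0,\dots,\mathsf X_N$ on agents;
\item a binary symbol $\Keeps$ from agents to objects;
\item on objects, the symbols of $L$, a unary symbol $\mathsf S_\rho$ for each rule $\rho$, and binary symbols $\Child$, $\Parent_1$, $\Parent_2$, $\Parent_3$.
\end{itemize}
Read $\Child(s,z)$ as `$z$ is a child of $s$' and $\Parent_j(s,y)$ as `$y$ is a $j$th parent of $s$'. The variable $x$ ranges over agents, and all other variables range over objects. Abbreviate
$$
\For_\rho(s,\bar y)\ =\ \mathsf S_\rho(s)\wedge\bigwedge_{1\leq j\leq k_\rho}\Parent_j(s,y_j),
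\qquad
\Owns(x,z)\ =\ \exists s.\,\Keeps(x,s)\wedge\Child(s,z).
$$
Let $\Phi$ be the conjunction of the sentences in Figure~\ref{fig.phi}. A \deffont{team} in a structure is a tuple $\bar x=(x_0,\dots,x_N)$ of agents with $x_i\in\mathsf X_i$. The team \deffont{owns} an object when each of its members does.
\end{defn}

\begin{figure}[t]
$$
\begin{array}{l@{\qquad}l}
(\Phi1)&\bigwedge_{i}\exists x.\,\mathsf X_i(x)\\[1.2ex]
(\Phi2)&\forall x,\bar y.\ \bigl(\phi_\rho(\bar y)\wedge\bigwedge_j\Owns(x,y_j)\bigr)\Rightarrow\exists s.\bigl(\For_\rho(s,\bar y)\wedge\Keeps(x,s)\bigr)\\[1.2ex]
(\Phi3)&\forall\bar y,s_0,\dots,s_N.\ \bigl(\bigwedge_{i}\For_\rho(s_i,\bar y)\bigr)\Rightarrow\exists z.\bigl(\chi_\rho(\bar y,z)\wedge\bigwedge_{i}\Child(s_i,z)\bigr)\\[1.2ex]
(\Phi4)&\neg\exists z.\ \Halt(z)\wedge\bigwedge_{i}\exists x.\bigl(\mathsf X_i(x)\wedge\Owns(x,z)\bigr)
\end{array}
$$
\caption{The sentence $\Phi$. Here $\rho$ ranges over rules, $0\leq i\leq N$, and $1\leq j\leq k_\rho$.}
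\label{fig.phi}
\end{figure}

\begin{rmrk}
\label{rmrk.one.variable}
$\Phi$ does not use equality, and it has just one variable of sort agent. Axiom $(\Phi4)$ says that no team owns a halting object, and it says this by considering the members of the team one at a time.
\end{rmrk}

\begin{prop}
\label{prop.halts}
If $\TM$ halts then $\Phi$ has no model.
\end{prop}
\begin{proof}
In a model of $\Phi$, choose a team $\bar x$ by $(\Phi1)$ and consider the $L$-structure on the objects it owns. Suppose $\phi_\rho(\bar y)$ holds there. By $(\Phi2)$ each $x_i$ keeps some $s_i$ with $\For_\rho(s_i,\bar y)$. By $(\Phi3)$ these have a common child $z$ with $\chi_\rho(\bar y,z)$, and the team owns $z$. So this $L$-structure satisfies the rules. By parts~2 and~3 of Lemma~\ref{lemm.grid} it has an element satisfying $\Halt$, which contradicts $(\Phi4)$.
\end{proof}

\section{A model with few orbits}
\label{sect.model}

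Throughout this section, suppose that $\TM$ does not halt.

\subsection{Safe structures}

We will build a model of $\Phi$ while ensuring that the objects owned by any team can be placed, locally, in the grid. It is convenient to use one-sorted structures in the signature of $\Phi$, with three further unary predicates marking \deffont{agents}, \deffont{shares}, and \deffont{cells}. When we evaluate $\Phi$, the objects are the shares and the cells.

\begin{defn}
The \deffont{view} of a team, written $\view(\bar x)$, consists of the cells it owns together with all shares. A \deffont{chart} of a set $F$ of objects is a function $h:F\to D$ that preserves the relations of $L$, and satisfies $h(s)=h(z)$ whenever $s,z\in F$ and $\Child(s,z)$.
\end{defn}

In other words, a chart is a homomorphism for the signature $L\cup\{\Child\}$, where $\Child$ is interpreted in $D$ as equality.

\begin{defn}
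\label{defn.safe}
A structure is \deffont{safe} when the following hold.
\begin{enumerate}
\item[(S1)]
Every element is exactly one of an agent, a share, and a cell. The $\mathsf X_i$ are nonempty, pairwise disjoint sets of agents. The $\mathsf S_\rho$ are sets of shares. The relations of $L$ hold only among cells. $\Keeps$ relates agents to shares, and $\Child$ and the $\Parent_j$ relate shares to cells.
\item[(S2)]
Each share $s$ lies in exactly one $\mathsf S_\rho$. It has exactly one $j$th parent $y_j$ for $j\leq k_\rho$, and none for $j>k_\rho$. Furthermore $\phi_\rho(\bar y)$ holds, and $\chi_\rho(\bar y,z)$ holds for every child $z$ of $s$.
\item[(S3)]
An agent that keeps a share owns its parents.
\item[(S4)]
For every team $\bar x$, every finite subset of $\view(\bar x)$ has a chart.
\end{enumerate}
\end{defn}

\begin{lemm}
\label{lemm.safe.theory}
The safe structures are the models of a consistent set of $\forall\exists$-sentences.
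\end{lemm}
\begin{proof}
(S1), (S2), and (S3) have this form. Condition (S4) is equivalent to the following: if a finite $(L\cup\{\Child\})$-structure has no homomorphism to $D$, then it has none into the view of any team. Membership of $\view(\bar x)$ is an existential condition, so for each such finite structure this is a universal sentence. The structure consisting of one team and nothing else is safe.
\end{proof}

\subsection{Growing safe structures}

\begin{prop}
\label{prop.grow}
Every existentially closed safe structure $M$ is infinite and satisfies $\Phi$.
\end{prop}
\begin{proof}
Adding an isolated agent that lies in no $\mathsf X_i$ preserves safety, so $M$ is infinite. $(\Phi1)$ is part of (S1). $(\Phi4)$ follows from (S4), since by Lemma~\ref{lemm.grid}(3) no element of $D$ satisfies $\Halt$. For the other two axioms it suffices to find the required witness in a safe extension of $M$.

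\emph{Axiom $(\Phi2)$.}\quad
Suppose $\phi_\rho(\bar y)$ holds and $x$ owns every $y_j$. Add a new share $s\in\mathsf S_\rho$, with parents $\bar y$ and no children, kept by $x$ alone. Ownership is unchanged, and (S1), (S2), and (S3) hold. A chart may send $s$ anywhere, so (S4) holds too.

\emph{Axiom $(\Phi3)$.}\quad
Suppose $\For_\rho(s_i,\bar y)$ for $0\leq i\leq N$. Add a new cell $z$, together with just the facts $\Child(s_i,z)$ and the conjuncts of $\chi_\rho(\bar y,z)$. All these mention $z$, so $M$ is a substructure of the result. Ownership of old cells is unchanged, and (S1), (S2), and (S3) hold.

For (S4), consider a team $\bar x$ and a finite $F\subseteq\view(\bar x)$. We may assume $z\in F$. Then every member of $\bar x$ keeps one of the $s_i$, so by (S3) the team owns every $y_j$. Thus in $M$ there is a chart $h$ of $(F\setminus\{z\})\cup\{y_1,\dots,y_{k_\rho}\}$. By (S2) $\phi_\rho(\bar y)$ holds, so $D\models\phi_\rho(h\bar y)$. By Lemma~\ref{lemm.grid}(1) there is a unique $d$ with $D\models\chi_\rho(h\bar y,d)$.

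Send $z$, and those $s_i$ that lie in $F$, to $d$, and follow $h$ on the rest of $F$. This preserves the relations of $L$. If $z'\in F$ is an old child of some $s_i$ then $\chi_\rho(\bar y,z')$ by (S2), so $h(z')=d$ by uniqueness. Therefore we have a chart of $F$.
\end{proof}

\subsection{Gluing safe structures}

Call a set of elements \deffont{closed} when it contains the parents of each of its shares. Suppose $M_1$ and $M_2$ induce the same structure on $C=M_1\cap M_2$. Write $M_1\cup M_2$ for the structure on their union in which each relation is the union of its interpretations in $M_1$ and in $M_2$. Both $M_i$ are substructures of it, and no relation connects $M_1\setminus C$ with $M_2\setminus C$.

\begin{prop}
\label{prop.glue}
For every $k$ there is a $q\geq k$ with the following property. Suppose $M_1$ and $M_2$ are safe and induce the same structure on $C=M_1\cap M_2$, and suppose that:
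\begin{enumerate}
\item
$C$ is closed in both $M_i$, has at most $k$ elements, and contains at most $N$ agents.
\item
Every substructure of either $M_i$ that contains $C$ and has at most $q$ elements embeds in the other, by an embedding fixing $C$ pointwise.
\end{enumerate}
Then $M_1\cup M_2$ is safe.
\end{prop}
\begin{proof}
(S1) and (S3) pass to the union. So does (S2), because a share in $C$ has the same parents on both sides.

For (S4), consider a team $\bar x$ of $M_1\cup M_2$ and a finite $F\subseteq\view(\bar x)$. Enlarging $F$, assume it contains every share in $C$. The team has $N+1$ distinct members, so one of them, $x_*$, is outside $C$. By symmetry assume $x_*\in M_1\setminus C$. Write
$$
F_1=F\cap M_1\qquad\text{and}\qquad Y=\{z\in F\cap M_2\mid z\text{ is a cell}\}.
$$

\emph{Step 1: dividing $Y$ into boundedly many classes.}\quad
Every $z\in Y\setminus C$ is a child of a share in $C$. For $x_*$ owns $z$, so $\Keeps(x_*,s)$ and $\Child(s,z)$ for some $s$. The first fact puts $s$ in $M_1$, and the second puts it in $M_2$.

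Partition $Y$ into \emph{classes} as follows. Each element of $Y\cap C$ forms a class by itself. Two elements of $Y\setminus C$ are in the same class when they are children of exactly the same shares in $C$. There are at most $r=k+2^k$ classes.

Choose $B\subseteq F\cap M_2$ consisting of the following.
\begin{enumerate}
\item[(a)]
The elements of $F\cap C$, and one element of each class.
\item[(b)]
For each symbol of $L$, and each tuple of classes such that the symbol holds of some tuple of members of these classes, the entries of one such tuple.
\item[(c)]
For each pair of classes such that some share in $F\setminus M_1$ has a child in each, one such share and two such children.
\end{enumerate}
Then $|B|\leq b$, where $b=k+r+(2|L|+3)r^2$. We take $q=k+(N+1)+(N+2)b$.

\emph{Step 2: $F_1\cup B$ has a chart.}\quad
For each cell $z\in F_1\cup B$ and each $i\leq N$, choose a share that is kept by $x_i$ and has $z$ as a child. If $z\notin B$ then $z\in M_1\setminus C$, so this share lies in $M_1$. Let $B'\subseteq M_2$ consist of $C$, $B$, the members of $\bar x$ that lie in $M_2$, and the chosen shares that lie outside $M_1$. Then $|B'|\leq q$, so $B'$ embeds in $M_1$ over $C$.

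Combine this embedding with the identity on $M_1$ to get a function $g:M_1\cup B'\to M_1$. It is a homomorphism, because every related tuple in $M_1\cup B'$ lies within $M_1$ or within $B'$. So $g\bar x$ is a team of $M_1$. The domain of $g$ includes all the chosen shares, so $g$ maps $F_1\cup B$ into $\view(g\bar x)$ as computed in $M_1$. Since $M_1$ is safe, the image has a chart. Composing with $g$ gives a chart $h$ of $F_1\cup B$.

\emph{Step 3: $F$ has a chart.}\quad
Two distinct elements of $B$ in the same class are children of a common share in $C$. That share lies in $F_1$, so $h$ gives the two elements the same value. We may therefore define $h'$ to agree with $h$ on $F_1$, and to send each $z\in Y$ to the value of $h$ on the members of $B$ in its class. The two clauses agree on $F_1\cap Y=Y\cap C$.

The remaining elements of $F$ are the shares $s\in F\setminus M_1$. The children of such an $s$ in $F$ all lie in $Y$, and by (c) they all have the same value under $h'$. Let $h'(s)$ be this value, or any value if there are no such children.

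We check that $h'$ is a chart. A tuple from $F$ in a relation of $L$ lies within $F_1$, where $h'=h$, or within $Y$, where we use (b). Now suppose $\Child(s,z)$ with $s,z\in F$. If $s\notin M_1$ then $h'(s)=h'(z)$ by definition. If $s,z\in M_1$ we use $h$. Otherwise $s\in M_1$ and $z\notin M_1$, so $s\in C$ and $z\in Y\setminus C$. A member $z'$ of $B$ in the class of $z$ is then also a child of $s$, and $h'(z)=h(z')=h(s)=h'(s)$.
\end{proof}

\begin{rmrk}
The bound on the number of agents in $C$ was used once, to find $x_*$. If a whole team lay in $C$, the same cell could occupy different positions in its computation on the two sides. Substructures of bounded size need not detect this.
\end{rmrk}

\subsection{Counting orbits}

\begin{thrm}
\label{thrm.model}
If $\TM$ does not halt then $\Phi$ has a countably infinite model $M$ with the following property. For every $\ell$, the automorphism group of $M$ has finitely many orbits on those $\ell$-tuples that contain at most $N$ agents.
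\end{thrm}
\begin{proof}
Apply Lemma~\ref{lemm.homogeneous} to the theory in Lemma~\ref{lemm.safe.theory}, obtaining $M$. By Proposition~\ref{prop.grow} it is an infinite model of $\Phi$.

Parents are cells, so appending parents extends an $\ell$-tuple to a closed tuple of length at most $4\ell$ with the same agents. It therefore suffices to consider closed tuples $\bar c$ of a fixed length $k$ with at most $N$ agents. Take $q$ from Proposition~\ref{prop.glue}. The \emph{profile} of $\bar c$ is the set of isomorphism types of pairs $(B,\bar c)$, where $B$ is a substructure of $M$ that contains $\bar c$ and has at most $q$ elements. The signature is finite, so there are finitely many profiles.

Suppose $\bar c$ and $\bar c'$ have the same profile. In particular $\bar c\mapsto\bar c'$ is an isomorphism of substructures. Take two copies $M_1$ and $M_2$ of $M$, disjoint except that $\bar c$ in the first is identified with $\bar c'$ in the second. By Proposition~\ref{prop.glue}, $M_1\cup M_2$ is safe. An existential formula true of the common tuple in one copy is true in the union. It is therefore true in the other copy, which is existentially closed. Thus $\tp_M(\bar c)=\tp_M(\bar c')$, and $\bar c$ and $\bar c'$ lie in the same orbit.
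\end{proof}

\section{Interpretation in algebras of relations}
\label{sect.interp}

Say that a solution $\bar R$ over $U$ has \deffont{few $N$-orbits} when $U$ is infinite, and some group of permutations of $U$ leaves each $R_i$ invariant and has finitely many orbits on $U^N$.

\subsection{Binary relations}

Variables can be eliminated by coding tuples as single elements and using projections \cite{tarskigivant}. We must not code tuples of agents, since a single element would then name a team. By Remark~\ref{rmrk.one.variable} it is enough to code tuples of objects.

\begin{prop}
\label{prop.binary}
From $\TM$ and $N$ we can compute a basic term of dimension $2$ that has no solution if $\TM$ halts, and has a solution with few $N$-orbits if $\TM$ does not halt.
\end{prop}
\begin{proof}
Write $\Phi$ using $\neg$, $\wedge$, and $\exists$, with variables among $x$ and $v_1,\dots,v_m$, where $m\geq2$. Regard each unary symbol $\mathsf P$ as binary, writing $\mathsf P(v,v)$ for $\mathsf P(v)$. Our unknowns are the symbols of $\Phi$ together with $A$, $O$, $W$, and $p_1,\dots,p_m$. Put
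$$
Z=A\cmp 1\cmp W\qquad\text{and}\qquad e_j=\bigcap_{l\neq j}(p_l\cmp p_l\conv).
$$
Translate formulae $\theta$ to terms $\theta^\circ$ as follows:
$$
\begin{array}{r@{\ }l@{\qquad}r@{\ }l}
\top^\circ&=Z&(\neg\theta)^\circ&=Z\cap-\theta^\circ\\
\mathsf X_i(x,x)^\circ&=(\mathsf X_i\cap\Id)\cmp Z&(\theta\wedge\theta')^\circ&=\theta^\circ\cap\theta'^\circ\\
\Keeps(x,v_j)^\circ&=A\cmp\Keeps\cmp p_j\conv&(\exists v_j.\theta)^\circ&=\theta^\circ\cmp e_j\\
\mathsf R(v_j,v_l)^\circ&=Z\cmp\bigl(\Id\cap(p_j\cmp\mathsf R\cmp p_l\conv)\bigr)&(\exists x.\theta)^\circ&=A\cmp1\cmp\theta^\circ.
\end{array}
$$
The required term is the following system (see Notation~\ref{nttn.box}), where $1\leq j\leq m$:
\begin{align}
&A\cup O\cup W\subseteq\Id,\qquad 1\cmp A\cmp1=1,\qquad 1\cmp W\cmp1=1,\label{eq.sorts}\\
&p_j\conv\cmp p_j\subseteq O,\qquad p_j\cmp1=W\cmp1,\label{eq.proj}\\
&W\cmp1\cmp O\subseteq e_j\cmp p_j,\label{eq.update}\\
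&\Phi^\circ=Z.\label{eq.phi}
\end{align}

Suppose \eqref{eq.sorts}--\eqref{eq.update} hold over a nonempty set $U$. By \eqref{eq.sorts} we may regard $A$, $O$, and $W$ as subsets of $U$, with $A$ and $W$ nonempty. By \eqref{eq.proj} each $p_j$ is a function from $W$ to $O$. By \eqref{eq.update}, given $w\in W$ and $y\in O$ there is a $w'\in W$ with $p_j(w')=y$ and $p_l(w')=p_l(w)$ for $l\neq j$.

Consider the two-sorted structure with agents $A$ and objects $O$, in which each symbol is interpreted by restricting the corresponding unknown. By induction on $\theta$,
$$
\theta^\circ=\{(a,w)\in A\times W\mid\theta(a,p_1(w),\dots,p_m(w))\text{ holds}\},
$$
where the case of $\exists v_j$ uses \eqref{eq.update}. So \eqref{eq.phi} holds if and only if this structure satisfies $\Phi$. If $\TM$ halts then by Proposition~\ref{prop.halts} there is no solution.

If $\TM$ does not halt, take $M$ from Theorem~\ref{thrm.model}. Let $A$ and $O$ be its agents and objects, let $W=O^m$ with projections $p_j$, and let $U$ be the disjoint union of $A$, $O$, and $W$. With the relations of $M$ this is a solution, and it is invariant under the natural action of the automorphism group of $M$. An $N$-tuple from $U$ is determined by the summands its entries lie in, together with a tuple from $M$ of length at most $Nm$ containing at most $N$ agents. So there are finitely many orbits on $U^N$.
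\end{proof}

The language of \cite{tarskigivant} has a single non-logical relation symbol. The next lemma lets us cover this case too.

\begin{lemm}
\label{lemm.one.unknown}
The term in Proposition~\ref{prop.binary} may be taken to have just one unknown.
\end{lemm}
\begin{proof}
Call the term $t(R_1,\dots,R_k)$. For a new unknown $Q$ define
\begin{align*}
\mu_0&=Q\cap\Id,&\mu_{i+1}&=\mu_0\cap\bigl(1\cmp\mu_i\cmp(Q\cap-\Id)\bigr),\\
\lambda_i&=\Id\cap-\mu_0\cap\bigl(1\cmp(\mu_i\cap-\mu_{i+1})\cmp Q\bigr),&r_i&=\lambda_0\cmp Q\cmp\lambda_i\cmp Q\cmp\lambda_0.
\end{align*}
Obtain $t'$ from $t$ by replacing $R_i$ by $r_i$, $\Id$ by $\lambda_0$, and $1$ by $\lambda_0\cmp1\cmp\lambda_0$, and by taking complements relative to $\lambda_0\cmp1\cmp\lambda_0$. Consider the system $1\cmp\lambda_0\cmp1=1$ and $t'=\lambda_0\cmp1\cmp\lambda_0$. Any solution of it gives a solution $\bar r$ of $t$ over the domain of $\lambda_0$.

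Conversely, let $\bar R$ solve $t$ over $U$. Take the set $U\times\{0,\dots,k\}$ together with new points $a_0,\dots,a_k$. Let $Q$ relate $a_i$ to $a_j$ for $i\leq j$, and $a_i$ to each $(u,i)$. For $i\geq1$ let it also relate $(u,0)$ to $(u,i)$, and $(u,i)$ to $(v,0)$ when $R_i(u,v)$. Then $\mu_i$ is the identity on $\{a_j\mid j\geq i\}$, $\lambda_i$ is the identity on $U\times\{i\}$, and $r_i$ is the copy of $R_i$ on $U\times\{0\}$. So $Q$ is a solution. If $\bar R$ has few $N$-orbits then so does $Q$: let the group act on first coordinates and fix the $a_i$.
\end{proof}

\subsection{Relations of higher arity}

In dimension $n\geq3$ we have neither equality nor substitution. We supply their place with an unknown $\Delta$, which matches up the first three coordinates.

\begin{lemm}
\label{lemm.higher}
Suppose $n\geq3$. From a basic term $t$ of dimension $2$ we can compute a basic term $t^*$ of dimension $n$, whose only cylindrifications are $\cyl_0,\cyl_1,\cyl_2$, such that:
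\begin{enumerate}
\item If $t$ has a solution with few $N$-orbits then so does $t^*$.
\item If $t^*$ has a solution then so does $t$.
\end{enumerate}
\end{lemm}
\begin{proof}
Replace $\Id$ in $t$ by a new unknown $E$, and add the conditions $E\cmp1=1$, $E\conv\subseteq E$, $E\cmp E\subseteq E$, and $E\cmp R\cmp E\subseteq R$ for each unknown $R$. Call the result $t'$. A solution of $t$ gives one of $t'$ by taking $E=\Id$. A solution of $t'$ gives one of $t$ by taking the quotient by the equivalence relation $E$.

Below, $(i,j,k)$ ranges over the orderings of $\{0,1,2\}$. Translate a term $u$ without $\Id$ to formulae $u[i,j]$ by following the Boolean structure and putting
$$
R[i,j]=R(v_i,v_j),\qquad u\conv[i,j]=u[j,i],\qquad(u\cmp u')[i,j]=\exists v_k.\,u[i,k]\wedge u'[k,j].
$$
The solutions of $t'$ are the models of $\Psi=\neg\exists v_0.\exists v_1.\neg t'[0,1]$.

Introduce an unknown $\Delta$, and six unknowns $R_{ij}$ for each unknown $R$ of $t'$. Translate formulae $\theta$ to terms $\theta^*$ by replacing $R(v_i,v_j)$ by $R_{ij}$, $\exists v_i$ by $\cyl_i$, and connectives by Boolean operations. Let $t^*$ be the system
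\begin{align}
&\cyl_j\cyl_k\Delta=1,\qquad\cyl_kR_{ij}=R_{ij},\label{eq.onto}\\
&(\cyl_j\Delta)\cap R_{ij}=(\cyl_j\Delta)\cap R_{kj},\qquad(\cyl_i\Delta)\cap R_{ij}=(\cyl_i\Delta)\cap R_{ik},\label{eq.move}\\
&\Psi^*=1.\label{eq.psi}
\end{align}

For part~1, take $E=\Id$, $\Delta=\{\bar u\mid u_0=u_1=u_2\}$, and $R_{ij}=\{\bar u\mid R(u_i,u_j)\}$, with the same set and the same group.

For part~2, suppose $t^*$ has a solution over $U$. Fixing the values of coordinates $3,\dots,n-1$ preserves the operations in $t^*$, so assume $n=3$. By \eqref{eq.onto} each of the three projections from $\Delta$ to $U$ is onto, and $R_{ij}$ depends only on coordinates $i$ and $j$. Write $R_{ij}(u,v)$ when it holds with $u$ in coordinate $i$ and $v$ in coordinate $j$.

Suppose $a,b\in\Delta$. The triple with $a_i,b_j,a_k$ in coordinates $i,j,k$ lies in $\cyl_j\Delta$. So by \eqref{eq.move}, $R_{ij}(a_i,b_j)$ is equivalent to $R_{kj}(a_k,b_j)$. Similarly it is equivalent to $R_{ik}(a_i,b_k)$. These moves connect all six pairs of indices:
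$$
01,\quad21,\quad20,\quad10,\quad12,\quad02.
$$
So we can define a relation $R$ on the nonempty set $\Delta$ by letting $R(a,b)$ mean $R_{ij}(a_i,b_j)$, independently of $i$ and $j$. By induction on $\theta$, for $a,b,c\in\Delta$ we have
$$
\theta(a,b,c)\text{ holds in }\Delta\quad\text{if and only if}\quad(a_0,b_1,c_2)\in\theta^*.
$$
The case of $\exists v_i$ uses that the $i$th projection is onto. By \eqref{eq.psi} we have a model of $\Psi$, and hence a solution of $t$.
\end{proof}

\begin{thrm}
\label{thrm.orbits}
Suppose $n\geq2$ and $N\geq1$. From a Turing machine $\TM$ we can compute a basic term $t_\TM$ of dimension $n$ such that:
\begin{enumerate}
\item If $\TM$ halts then $\Box t_\TM=0$ is valid.
\item If $\TM$ does not halt then $t_\TM$ has a solution with few $N$-orbits over every infinite set.
\end{enumerate}
If $n=2$ then $t_\TM$ has just one unknown.
\end{thrm}
\begin{proof}
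Proposition~\ref{prop.binary} and Lemmas~\ref{lemm.one.unknown} and~\ref{lemm.higher} give everything except that in part~2 the infinite set is arbitrary. For that, take a solution $\bar R$ over an infinite $U$, invariant under a group $G$ with $r$ orbits on $U^N$. Form a two-sorted structure from $U$, $\bar R$, $G$, and the action. Its first-order theory says that $\bar R$ is a solution, that $G$ is a group acting on $U$ and preserving $\bar R$, and that there are $r$ orbits on $U^N$. By compactness and the L\"owenheim--Skolem theorem, this theory has a model whose first sort has any prescribed infinite cardinality.
\end{proof}

\section{Non-finitizability}
\label{sect.main}

\subsection{Algebras}

For algorithmic purposes, a finite algebra of finite signature is given by its operation tables.

\begin{thrm}
\label{thrm.main}
Suppose $n\geq2$ and $U$ is infinite. Let $\Full$ be $\Rel_n(U)$ with the basic operations and finitely many further operations, each logical or just finitely supported. Suppose $\mathcal K$ is a class of algebras of the same signature, closed under isomorphism, such that:
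\begin{enumerate}
\item Every finite subalgebra of $\Full$ is in $\mathcal K$.
\item Every member of $\mathcal K$ satisfies every valid basic equation.
\end{enumerate}
Then the set of finite members of $\mathcal K$ is not recursively enumerable.
\end{thrm}
\begin{proof}
Choose a finite $A\subseteq U$ supporting all the operations, and apply Theorem~\ref{thrm.orbits} with $N=n+|A|$. We claim that $\TM$ does not halt if and only if some finite member of $\mathcal K$ has $0\neq1$ and has elements $\bar a$ with $t_\TM(\bar a)=1$.

Suppose $\TM$ does not halt. Then $t_\TM$ has a solution over $U$ with few $N$-orbits. By Lemma~\ref{lemm.finite.subalgebra} it lies in a finite subalgebra of $\Full$. This subalgebra has $0\neq1$, and is in $\mathcal K$ by condition~1.

Suppose $\TM$ halts. Then the basic equations $\Box t_\TM=0$ and $\Box1=1$ are valid, so they hold in $\mathcal K$ by condition~2. In a member of $\mathcal K$, then, $t_\TM(\bar a)=1$ implies $0=\Box t_\TM(\bar a)=\Box1=1$.

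This proves the claim. Whether a given finite algebra has $0\neq1$ and has such elements $\bar a$ is decidable. So an enumeration of the finite members of $\mathcal K$ would give an enumeration of the machines that do not halt, which is impossible.
\end{proof}

\begin{corr}[The finitization problem]
\label{corr.finitization}
Suppose $n\geq2$. Add finitely many operation symbols to the basic ones, and for each nonempty set $U$ interpret them by logical operations on $\Rel_n(U)$, obtaining an algebra $\Full(U)$. Let $\mathcal K$ be any of the following:
\begin{itemize}
\item the variety, or the quasivariety, generated by the $\Full(U)$;
\item the class of algebras embeddable in a product of the $\Full(U)$;
\item the class of algebras embeddable in some $\Full(U)$.
\end{itemize}
Then membership of $\mathcal K$ is undecidable for finite algebras. In particular $\mathcal K$ is not axiomatised by finitely many equations, nor by finitely many sentences of first-order or second-order logic.
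\end{corr}
\begin{proof}
Each class satisfies the conditions of Theorem~\ref{thrm.main} for $\Full=\Full(\mathbb N)$. Truth of a fixed first-order or second-order sentence in a finite algebra is decidable.
\end{proof}

We might ask for less, and use the new operations only to derive the laws of the old ones. This fails too.

\begin{corr}
\label{corr.universal}
Let $\Full$ be as in Theorem~\ref{thrm.main}, and let $\Sigma$ be a finite set of universal sentences true in $\Full$. Then some valid basic equation fails in some finite model of $\Sigma$. If $n=2$, the equation can be taken to have at most one variable.
\end{corr}
\begin{proof}
The class of finite models of $\Sigma$ is decidable and satisfies condition~1 of Theorem~\ref{thrm.main}, so it violates condition~2. The proof of the theorem uses condition~2 only for $\Box1=1$ and the valid equations $\Box t_\TM=0$, so one of these fails. If $n=2$, they have at most one variable.
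\end{proof}

\begin{rmrk}
A finite $\Sigma$ mentions finitely many operations, so Corollary~\ref{corr.universal} remains true if $\Full$ carries \emph{all} logical operations at once.

Nor does it help to add finitely many further sorts $\Rel_k(U)$, with logical operations between them. Take $N$ to be the largest arity that occurs. The invariant relations of all the sorts then form a finite many-sorted subalgebra, and the proof of Theorem~\ref{thrm.main} is unchanged.
\end{rmrk}

\subsection{Proof systems}

Continue with the algebras $\Full(U)$ of Corollary~\ref{corr.finitization}. Read terms as formulae, and call a formula \deffont{valid} when it has value $1$ under every assignment in every $\Full(U)$. For $n\geq3$ this is the logic of formula schemes in $n$ variables, extended by the chosen connectives and quantifiers.

A \deffont{scheme} is an expression $t_1,\dots,t_r\,/\,t$, and is an axiom scheme if $r=0$. Its instances are obtained by substituting arbitrary formulae for its variables. It is \deffont{sound} when every instance with valid premises has a valid conclusion.

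\begin{corr}
\label{corr.hilbert}
For every finite set of sound schemes, some valid formula in the basic connectives is not derivable. Hence no finite set of schemes derives exactly the valid formulae.
\end{corr}
\begin{proof}
Derivable formulae are valid, so we may discard any scheme that has no instance with valid premises. Consider a remaining scheme $t_1,\dots,t_r\,/\,t$. Write $p=t_1\cap\dots\cap t_r$, with $p=1$ if $r=0$, and choose a substitution $\sigma$ such that $p\sigma$ is valid. Define another substitution by
$$
\sigma'(R)=(\Box p\cap R)\cup((-\Box p)\cap\sigma(R)).
$$
Under an assignment with $p=1$, each $\sigma'(R)$ has the value of $R$. Under any other assignment it has the value of $\sigma(R)$. So $p\sigma'$ is valid, and by soundness so is $t\sigma'$. Thus $t=1$ under every assignment with $p=1$. That is, the universal sentence $(t_1=1\wedge\dots\wedge t_r=1)\Rightarrow t=1$ holds in $\Full(\mathbb N)$.

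Let $\Sigma$ consist of these sentences and the axioms of Boolean algebra. By Corollary~\ref{corr.universal}, some valid basic equation $u=v$ fails in a model of $\Sigma$. Every derivable formula is identically $1$ in that model, but the valid formula $(u\cap v)\cup((-u)\cap(-v))$ is not.

Finally, if a set of schemes derives exactly the valid formulae then each of its schemes is sound, so the first part applies.
\end{proof}

\section{Conclusions}
\label{sect.conclusions}

\subsection{Related work}
\label{subsect.related}

\subsubsection{Earlier negative results}

Non-finite axiomatisability for the standard operations is due to Monk \cite{monk64,monk69}, and for polyadic and diagonal-free algebras to Johnson \cite{johnson}. The closest predecessor of Corollaries~\ref{corr.finitization} and~\ref{corr.hilbert} is Bir\'o's theorem \cite{biro}, which treats expansions of relation, cylindric, and polyadic equality algebras by first-order definable operations. Further partial results restrict the new operations or the form of the axioms; see \cite{andreka,mns} and the survey \cite{sayedahmed}.

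Hirsch and Hodkinson proved that representability of finite relation algebras is undecidable \cite{hh}, and Hodkinson extended this to cylindric, polyadic, and diagonal-free algebras of finite dimension \cite{hodkinson}. These results are the case of Corollary~\ref{corr.finitization} in which the operations are the standard ones, and the idea of encoding an undecidable grid problem in a finite algebra of relations is theirs. They construct the algebra explicitly from the problem. We construct only an equation, and show that it can be solved in some finite algebra consisting of all the invariants of a group. It is this last property that lets us handle unknown operations.

\subsubsection{Positive results}

The symmetry hypothesis of Theorem~\ref{thrm.main} cannot be dropped. Tarski proved that a relation algebra with a pair of conjugated quasiprojections is representable \cite[8.4(iii)]{tarskigivant}. So with two constants for the projections of a pairing function, finitely many equations entail all valid basic equations of dimension $2$; see also \cite{maddux89}. These constants are not finitely supported.

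Finite arity also matters. For relations of arity $\omega$, Sain obtained a finite axiomatisation of logic without equality using logical operations \cite{sain}, and Sain and Gyuris obtained positive results for logic with equality \cite{saingyuris}. We do not address the stronger forms of the problem in arity $\omega$.

Finally, one can leave ordinary equational reasoning. Venema axiomatises cylindric modal logic using a rule with a freshness condition \cite{venema}. Gabbay's nominal algebras \cite{gabbay} use freshness conditions and an unbounded supply of names. Corollaries~\ref{corr.universal} and~\ref{corr.hilbert} show that when the number of variables is bounded, no stock of logical connectives can replace such devices.

\subsubsection{Sources of the methods}

The fact that logical operations preserve invariance under a group is classical; see \cite[\S3.5]{tarskigivant} and \cite{jonsson}. It is also the principle of equivariance on which \cite{gabbay} relies.

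Section~\ref{sect.model} adapts methods for building universal structures with forbidden configurations. Cherlin, Shelah, and Shi count types in existentially closed models \cite{css}, and Hubi\v cka and Ne\v set\v ril use gluing with finitely many kinds of boundary behaviour \cite{hn}. Their aim is an $\omega$-categorical structure. Ours need only have few orbits below a threshold, and must support an arbitrary computation above it. The use of shares for this purpose was suggested by secret sharing \cite{shamir}.

The translations in Section~\ref{sect.interp} adapt familiar devices: projections \cite{tarskigivant}, coding several relations by one, and simulating diagonals \cite{johnson}. The switching substitution in Corollary~\ref{corr.hilbert} is standard for discriminator varieties \cite{burris}.

\subsection{Future work}

\begin{enumerate}
\item
\emph{Axioms with boundedly many variables.}\quad
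Representable relation algebras have no equational axiomatisation, even an infinite one, in finitely many variables \cite{jonsson}. Does this persist after adding logical operations? Our argument does not decide this.
\item
\emph{All tuples at once.}\quad
The term in Theorem~\ref{thrm.orbits} depends on $N$. Can one compute a single term that has no solution if the machine halts, and an $\omega$-categorical solution if it does not?
\item
\emph{Finite underlying sets.}\quad
Theorem~\ref{thrm.main} uses an infinite $U$. What happens to Corollary~\ref{corr.universal} if $\Sigma$ need only hold over finite sets?
\end{enumerate}

\subsection{Summary}

Logical operations cannot break symmetry, so sufficiently symmetric relations generate a finite algebra whichever logical operations we allow. Such relations can still witness that a Turing machine runs for ever. Together these two facts rule out a finite axiomatisation for every logical expansion of relation algebra, and of cylindric or polyadic algebra in each finite dimension from three upwards.

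\end{document}
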